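\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\tint}{{\textstyle\int}}

\title{On finiteness of geometrically formal homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every dimension the geometrically formal manifolds fall
into finitely many real homotopy types. There are also only finitely many
real cohomology algebras of closed quasiregularly elliptic manifolds, and of
closed manifolds elliptic in the sense of Gromov, in each dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

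This paper is about the possible real homotopy types of geometrically formal
manifolds. Following Kotschick~\cite{K}, a Riemannian metric on a closed
oriented manifold is called formal if its harmonic forms are closed under
the wedge product, and a manifold carrying such a metric is called
geometrically formal. Such a manifold is formal in the sense of
Sullivan~\cite{S}. The model examples are the compact symmetric spaces, and
the basic problem is to understand how much more general the class is.

Kotschick~\cite{K} showed that the Betti numbers of a geometrically formal
manifold are bounded by those of the torus, and that up to dimension four
the real cohomology algebra is that of a symmetric space. Kotschick and
Terzi\'c~\cite{KT} proved that many generalised symmetric spaces are not
geometrically formal, and raised the question whether there is a reasonable
class of non-symmetric homogeneous examples. They later found some among the
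Stiefel manifolds~\cite{KT2}. Further obstructions, for particular
cohomology algebras or particular kinds of metrics, are contained
in~\cite{KT2,GN,AZ,T}. These results leave open whether geometrically formal
manifolds can have moduli. A bound on the Betti numbers does not prevent
this: homogeneous spaces of a fixed dimension already have infinitely many
real cohomology algebras~\cite{He}, compare also~\cite{To}.

We shall prove that there are no moduli. \emph{In every dimension there are
only finitely many real homotopy types of geometrically formal manifolds.}
No assumption is made on the fundamental group, the curvature or the
symmetries. The conclusion holds even if one records, together with the cup
product, the Hodge star operator of the metric. Thus the discreteness of the
class of symmetric spaces is a consequence of geometric formality alone. In
particular, geometric formality fails for the generic member of any
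algebraic family with varying real cohomology, and we exhibit such families
of formal homogeneous spaces and of rationally highly connected formal
manifolds.

The proof is short, and uses only that the cohomology embeds in the exterior
algebra of $\R^n$. Embeddings of this kind were established by Heikkil\"a
and Pankka~\cite{HP} for quasiregularly elliptic manifolds, strengthening
the Betti number bounds of Bonk--Heinonen and Prywes~\cite{BH,P}, and by
Berdnikov, Guth and Manin~\cite{BGM} for manifolds which are elliptic in the
sense of Gromov. We therefore obtain finiteness of the real cohomology
algebras in these two classes as well.

The key observation is that a Poincar\'e duality subalgebra can move inside
the exterior algebra, but cannot change its isomorphism type while doing so.
The reason is that it has a complement which is a module over it. A
splitting of this kind was used by Milivojevi\'c, Stelzig and
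Zoller~\cite{MSZ} to show that formality is preserved under domination.
Rigidity theorems for subalgebras go back to Richardson~\cite{R}, and a
recent finiteness theorem for separable subalgebras is in~\cite{AGP}. Those
theorems give rigidity up to conjugacy, which is false in our situation.

Our argument reduces the classification in each dimension to a finite list
of candidates, which can be computed in principle. It does not tell us which
candidates are realised by formal metrics.

Section~\ref{s:coh} recalls the known facts we use.
Section~\ref{s:sub} contains the algebraic rigidity statement, from which
the finiteness theorems are deduced in Section~\ref{s:finite}. These are
applied in Section~\ref{s:fail} to families of formal manifolds. In
Section~\ref{s:sharp} we show that real coefficients cannot be replaced by
rational ones, and that for elliptic manifolds our doubly exponential bound
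is of the right order.

\section{The real cohomology of geometrically formal manifolds}\label{s:coh}

All manifolds are smooth, closed, connected and oriented. Cohomology has
real coefficients unless others are specified. The \emph{real homotopy
type} of a manifold is the class of its de Rham algebra under the
equivalence relation generated by quasi-isomorphisms.

\subsection{Poincar\'e duality algebras}
Algebras are graded-commutative and unital, subalgebras are graded and
contain $1$, and homomorphisms preserve degrees. A \emph{Poincar\'e duality
algebra} of dimension $n$ is a finite-dimensional algebra
$A=A^0\oplus\ldots\oplus A^n$, with $A^0$ the ground field, together with a
linear form $\int$ supported on $A^n$ for which the pairing
$(a,b)\mapsto\int ab$ is non-degenerate.

We write $\Lambda_n$ for the algebra of alternating forms on oriented
Euclidean $\R^n$. It is a Poincar\'e duality algebra, with $\int$ the
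coefficient of the volume form, and it carries the Hodge operator $*$.

\begin{defn}
A subalgebra $A\subset\Lambda_n$ is \emph{non-degenerate} if the pairing
$\int ab$ is non-degenerate on $A$. It is \emph{$*$-invariant} if $*A=A$.
\end{defn}
Since $\int a\wedge *a=|a|^2$ for homogeneous $a$, every $*$-invariant
subalgebra is non-degenerate.

\subsection{Formal metrics}
By the Hodge theorem a metric on $M$ determines an operator $*$ on
$H^*(M)$. Formality of a metric is unaffected by constant rescaling, so we
may normalise the volume. The next lemma is essentially contained
in~\cite{K}.

\begin{lem}\label{l:eval}
If an $n$-manifold $M$ carries a formal metric of volume one, then
$(H^*(M),\int_M,*)$ is isomorphic to $(A,\int,*)$ for a $*$-invariant
subalgebra $A\subset\Lambda_n$. Moreover, the real homotopy type of $M$ is
determined by the algebra $H^*(M)$.
\end{lem}
\begin{proof}
The harmonic forms are a subalgebra of the de Rham algebra with zero
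differential, and the inclusion is a quasi-isomorphism. This gives the last
claim, and identifies $H^*(M)$ with the algebra of harmonic forms.

If $\alpha$ is a harmonic $k$-form, then so is the $n$-form
$\alpha\wedge*\alpha=|\alpha|^2\,dvol$, and hence $|\alpha|$ is constant.
Evaluation at a point is therefore an injective homomorphism from the
harmonic forms to $\Lambda_n$. It commutes with $*$, and it preserves $\int$
because the volume is one.
\end{proof}

\subsection{Elliptic manifolds}
An $n$-manifold $M$ is \emph{quasiregularly elliptic} if there is a
non-constant quasiregular map $\R^n\to M$. It is \emph{elliptic} in the
sense of Gromov~\cite{G} if there is a Lipschitz map $f\colon\R^n\to M$ with
\[
\limsup_{r\to\infty}\ r^{-n}\int_{B_r(0)}f^*dvol>0 \ .
\]
A survey of both notions is given in~\cite{MP}.

\begin{thm}[\cite{HP,BGM}]\label{t:embed}
If an $n$-manifold $M$ is quasiregularly elliptic or elliptic, then $H^*(M)$
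embeds in $\Lambda_n$ as a graded algebra. Conversely, a simply connected
formal $n$-manifold whose cohomology embeds in $\Lambda_n$ is elliptic.
\end{thm}
The image of such an embedding contains the volume form, and so it is
non-degenerate by Poincar\'e duality on $M$.

\subsection{Realisation by manifolds}
For the examples we use the following case of the realisation theorem of
Sullivan and Barge, in which all the Pontryagin classes are taken to be
zero.

\begin{thm}[\cite{S,B}]\label{t:real}
Let $A$ be a Poincar\'e duality algebra over $\Q$ of dimension $n\geq 5$
with $A^1=0$. If $n$ is divisible by $4$, assume that $A^{n/2}=0$. Then
there is a simply connected formal $n$-manifold with rational cohomology
algebra $A$.
\end{thm}

\subsection{Real algebraic sets}
We shall bound numbers of components using Milnor's estimate.

\begin{thm}[\cite{M}]\label{t:milnor}
A subset of $\R^m$ defined by polynomial equations of degree at most $k$ has
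at most $k(2k-1)^{m-1}$ connected components.
\end{thm}

We also need two standard facts about a real algebraic set $X$,
see~\cite{BCR}. First, two points in one component of $X$ are joined by a
continuous semi-algebraic path in $X$. Such a path is analytic away from
finitely many points, on either side of which it is given by convergent
Puiseux series. After reparametrisation it is therefore a concatenation of
finitely many $C^1$ paths. Second, if $X$ is defined over $\Q$, then every
component contains a point with algebraic coordinates, and such points can
be found by a cylindrical algebraic decomposition.

\section{The non-degenerate subalgebras of an exterior algebra}\label{s:sub}

In this section we prove the algebraic statement behind all our finiteness
results. We put
\[
\beta(n)=5^{\binom{2n}{n}} \ .
\]

\begin{prop}\label{p:finite}
The non-degenerate subalgebras $A\subset\Lambda_n$ give fewer than
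$\beta(n)$ isomorphism classes of pairs $(A,\int)$. The $*$-invariant
subalgebras give fewer than $\beta(n)$ isomorphism classes of triples
$(A,\int,*)$. In both cases every class has a representative defined over
the real algebraic numbers.
\end{prop}

We parametrise subalgebras by projections, as is customary for Frobenius
subalgebras, cf.~\cite{GP}. For a graded subspace $A\subset\Lambda_n$ let
\[
A^{\perp}=\{\,b\in\Lambda_n \ \vert\ \tint ab=0 \text{ for all } a\in A\,\} \ .
\]
This is a graded subspace, and by graded commutativity the order of $a$ and
$b$ in its definition is immaterial. If $A$ is a non-degenerate subalgebra,
then $\Lambda_n=A\oplus A^{\perp}$. The projection $P$ onto $A$ along
$A^{\perp}$ preserves degrees and satisfies
\begin{equation}\label{eq:X}
\begin{gathered}
P^2=P \ ,\qquad \tint (Pa)\,b=\tint a\,(Pb) \ ,\\
P1=1 \ ,\qquad P(Pa\cdot Pb)=Pa\cdot Pb
\end{gathered}
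\end{equation}
for all $a,b\in\Lambda_n$. Conversely, if a degree-preserving linear map $P$
satisfies~\eqref{eq:X}, then its image $A$ is a non-degenerate subalgebra,
and its kernel is $A^{\perp}$.

Let $X_n$ be the set of solutions of~\eqref{eq:X}, and let
$X_n^*\subset X_n$ be the subset where $P$ commutes with $*$. If $A$ is
$*$-invariant, then $A^{\perp}$ is its Euclidean orthogonal complement, and
is also preserved by $*$. Thus $X_n^*$ parametrises exactly the
$*$-invariant subalgebras.

\begin{lem}\label{l:path}
Let $P_t$, $0\leq t\leq 1$, be a $C^1$ path in $X_n$, and let $A_t$ be the
image of $P_t$. Then there are algebra isomorphisms $U_t\colon A_0\to A_t$
preserving $\int$. If the path lies in $X_n^*$, then the $U_t$ can be chosen
to commute with $*$.
\end{lem}
\begin{proof}
We use Kato's transport equation~\cite{Ka}. Differentiating $P^2=P$ gives
\begin{equation}\label{eq:PP}
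\dot P=\dot PP+P\dot P \ ,\qquad P\dot PP=0 \ .
\end{equation}
Put $K=\dot PP-P\dot P$, and let $U_t$ be the solution of the linear
equation $\dot U=KU$ with $U_0=\mathrm{Id}$. Each $U_t$ is a
degree-preserving linear automorphism of $\Lambda_n$. If all $P_t$ commute
with $*$, then so do all $K_t$, and hence all $U_t$.

From~\eqref{eq:PP} we get $KP-PK=\dot P$, so that
\[
\frac{d}{dt}\,(U^{-1}PU)=U^{-1}(\dot P-KP+PK)\,U=0 \ .
\]
Thus $U_t$ maps $A_0$ bijectively onto $A_t$. For $a\in A_0$ write
$a_t=U_ta$. Since $a_t=P_ta_t$ and $PKP=0$, we have
$P_t\dot a_t=P_tK_tP_ta_t=0$. In other words,
\begin{equation}\label{eq:perp}
\dot a_t\in A_t^{\perp} \ .
\end{equation}

Now let $a,b,c\in A_0$ be homogeneous. By~\eqref{eq:perp} the function
$\int a_tb_t$ is constant. Next,
\[
\frac{d}{dt}\tint a_tb_tc_t
=\tint\dot a_t\,(b_tc_t)\pm\tint\dot b_t\,(a_tc_t)+\tint (a_tb_t)\,\dot c_t \ .
\]
As $A_t$ is a subalgebra, the three products in brackets lie in $A_t$, and
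so all three terms vanish by~\eqref{eq:perp}. Hence $\int a_tb_tc_t$ is
constant too. Applying the first conclusion to the pair $ab,\,c\in A_0$, and
the second one to $a,b,c$, we find
\[
\tint (ab)_t\,c_t=\tint abc=\tint (a_tb_t)\,c_t \ .
\]
Both $(ab)_t$ and $a_tb_t$ lie in $A_t$, the $c_t$ span $A_t$, and the
pairing on $A_t$ is non-degenerate. Therefore $(ab)_t=a_tb_t$.

We have shown that $U_t\colon A_0\to A_t$ is a multiplicative bijection. In
particular $1_t=1$, and then $\int a_t=\int a_t1_t=\int a$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:finite}]
The degree-preserving endomorphisms of $\Lambda_n$ form a vector space of
dimension
\[
m=\sum_{k=0}^n\binom{n}{k}^2=\binom{2n}{n} \ .
\]
Letting $a$ and $b$ in~\eqref{eq:X} run through the monomial basis, we see
that $X_n$ and $X_n^*$ are defined in this space by polynomial equations of
degree at most $3$ with integer coefficients. By Theorem~\ref{t:milnor} each
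of them has at most $3\cdot 5^{m-1}<\beta(n)$ components. Two points in the
same component are joined by finitely many $C^1$ paths, so by
Lemma~\ref{l:path} they define isomorphic pairs, respectively triples.
Finally, each component contains a projection with algebraic entries, whose
image is defined over the real algebraic numbers.
\end{proof}

\begin{rem}
The subalgebras themselves do have moduli. For $n\geq 9$ and any non-zero
$3$-form $\alpha$, the span of $1$, $\alpha$, $*\alpha$ and the volume form
is a $*$-invariant subalgebra. Since $\binom{n}{3}>n^2$, these subalgebras
form infinitely many $GL_n(\R)$-orbits.
\end{rem}

\begin{rem}
Non-degeneracy cannot be dropped. On $\R^6$ consider the $2$-forms
$\sum m_{ij}\,e_i\wedge e_{j+3}$ with
\[
(m_{ij})=\begin{pmatrix}
a\xi & b\zeta & c\eta\\ c\zeta & a\eta & b\xi\\ b\eta & c\xi & a\zeta
\end{pmatrix} \ .
\]
For fixed $a,b,c$ they form a space with coordinates $\xi,\eta,\zeta$, on
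which the cube is proportional to
$(a^3+b^3+c^3)\,\xi\eta\zeta-abc\,(\xi^3+\eta^3+\zeta^3)$. The $j$-invariant
of this cubic varies with $a,b,c$. So these spaces generate a continuum of
pairwise non-isomorphic subalgebras of $\Lambda_6$.
\end{rem}

\section{Finiteness of real homotopy types}\label{s:finite}

We can now prove our main result.

\begin{thm}\label{t:main}
For every $n$, the geometrically formal $n$-manifolds fall into fewer than
$\beta(n)$ real homotopy types.

More precisely, as $M$ ranges over all $n$-manifolds and $g$ over all formal
metrics of volume one on $M$, the triples $(H^*(M),\int_M,*_g)$ fall into
fewer than $\beta(n)$ isomorphism classes. Each class has a representative
defined over the real algebraic numbers.
\end{thm}
\begin{proof}
By Lemma~\ref{l:eval} each triple is that of a $*$-invariant subalgebra of
$\Lambda_n$, so the second statement follows from
Proposition~\ref{p:finite}. The first one follows from the second and from
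the last claim of Lemma~\ref{l:eval}.
\end{proof}

\begin{rem}
The $L^2$ inner product on $H^k(M)$ is $\int_M a\wedge*b$. Hence, for formal
metrics of volume one, the singular values of all the cup products
$H^k\otimes H^l\to H^{k+l}$ belong to a finite set of algebraic numbers
depending only on $n$. A list of candidates for the triples is obtained by
computing a point in each component of $X_n^*$.
\end{rem}

In the same way, Theorem~\ref{t:embed} and Proposition~\ref{p:finite} give:

\begin{thm}\label{t:elliptic}
For every $n$, the $n$-manifolds which are quasiregularly elliptic or
elliptic have fewer than $\beta(n)$ different real cohomology algebras, up
to isomorphism. In particular, those which are formal fall into fewer than
$\beta(n)$ real homotopy types.
\end{thm}

\begin{rem}
Theorem~\ref{t:elliptic} also holds for the scalable manifolds of Berdnikov
and Manin~\cite{BM} and for the conformally formal manifolds of
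Kangasniemi~\cite{Kan}, because the embedding of the cohomology in
$\Lambda_n$ is proved in those papers.
\end{rem}

\begin{rem}
The proof of Lemma~\ref{l:path} works equally well for bigraded algebras
over $\C$. Suppose that a compact connected complex manifold has a Hermitian
metric whose $\bar\partial$-harmonic forms are closed under products. These
forms then have constant length~\cite{ST}, so the Dolbeault cohomology
embeds in the complex exterior algebra, and its image is non-degenerate by
Serre duality. Thus, in each dimension, such manifolds have only finitely
many Dolbeault cohomology algebras.
\end{rem}

\section{Failure of geometric formality in families}\label{s:fail}

In this section we apply Theorem~\ref{t:main} to families of formal
manifolds. The simplest case is a deformation of the cohomology of a product
of three spheres. For an even number $p\geq 2$ and a rational number
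$s\neq 1$ let
\begin{equation}\label{eq:hesse}
A_{p,s}=\Q[x_0,x_1,x_2]/\langle x_j^2-s\,x_{j+1}x_{j+2} \ \vert\ j\in\Z_3\rangle \ ,
\end{equation}
where the $x_j$ have degree $p$. At a common complex zero of the three
relations we have $(1-s^3)(x_0x_1x_2)^2=0$. Then one coordinate vanishes,
and the relations force the other two to vanish. So $A_{p,s}$ is a complete
intersection, and hence a Poincar\'e duality algebra of dimension $3p$, with
Poincar\'e polynomial $(1+t^p)^3$. By Theorem~\ref{t:real} it is the
rational cohomology of a simply connected formal manifold $M_{p,s}$. For
$s=0$ we may take the symmetric space $S^p\times S^p\times S^p$.

\begin{thm}\label{t:hesse}
Fix an even $p\geq 2$. For all but finitely many $s$, no manifold with the
real cohomology of $M_{p,s}$ is geometrically formal, elliptic or
quasiregularly elliptic.
\end{thm}
\begin{proof}
The relations give $x_j^3=s\,x_0x_1x_2$, and $x_j^2x_k=s^3x_j^2x_k$ for
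$k\neq j$, so that the latter monomials vanish. Hence $x_0x_1x_2$ spans the
top degree, and
\[
(\xi x_0+\eta x_1+\zeta x_2)^3
=\big(s\,(\xi^3+\eta^3+\zeta^3)+6\,\xi\eta\zeta\big)\,x_0x_1x_2 \ .
\]
The plane cubic defined by this form is an invariant of the real algebra.
These cubics belong to the Hesse pencil. They are smooth for $s\neq 0,-2$,
and their $j$-invariant is a non-constant rational function of $s$,
see~\cite{AD}. Each real isomorphism class thus contains only finitely many
of the $A_{p,s}\otimes\R$, and the claim follows from
Theorems~\ref{t:main} and~\ref{t:elliptic}.
\end{proof}

So formality does not imply geometric formality even if the total Betti
number is $8$ and the rational connectivity is arbitrarily large.

We next turn to homogeneous spaces. Let $G=Sp(2)\times Sp(2)\times Sp(2)$. A
point $\lambda=(l_1,m_1,l_2,m_2,l_3,m_3)\in\R^{18}$, viewed as six linear
forms on $\R^3$, defines a linear map from $\R^3$ to the Lie algebra of the
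standard maximal torus of $G$. If $\lambda$ is rational and this map is
injective, its image is tangent to a $3$-torus $T_\lambda\subset G$.

\begin{thm}\label{t:homog}
There is a non-zero polynomial $f$ on $\R^{18}$ such that for all rational
$\lambda$ with $f(\lambda)\neq 0$ the space $G/T_\lambda$ is a simply
connected formal $27$-manifold which is not geometrically formal. These
spaces have infinitely many real homotopy types.
\end{thm}
\begin{proof}
The Weyl invariants of $G$ restrict to $q_i=l_i^2+m_i^2$ and $l_i^2m_i^2$,
for $i=1,2,3$. Let $U\subset\R^{18}$ be the Zariski open set where the $q_i$
have no common zero in $\C^3\setminus\{0\}$. It contains the point
$\lambda_0=(y,z,z,x,x,y)$, where the $q_i$ span $Q_0=\langle
x^2,y^2,z^2\rangle$. For $\lambda\in U$ the above linear map is injective,
and the $q_i$ form a regular sequence. The quotient
$\R[x,y,z]/\langle q_1,q_2,q_3\rangle$ then vanishes in polynomial degrees
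$\geq 4$, so the $l_i^2m_i^2$ lie in the ideal generated by the $q_i$. For
rational $\lambda\in U$ this says that $G/T_\lambda$ is of Cartan type.
By~\cite{GHV}, see also~\cite[Sections 2 and 3]{KT}, it is formal, and
\[
H^*(G/T_\lambda)\cong\R[x,y,z]/\langle q_1,q_2,q_3\rangle
\otimes\wedge(v_1,v_2,v_3) \ ,
\]
with $x,y,z$ of degree $2$ and the $v_i$ of degree $7$. It is simply
connected because $G$ is, and $T_\lambda$ is connected.

Let $\nu(\lambda)$ be the span of the $q_i$, considered as a point of the
$9$-dimensional Grassmannian of $3$-planes in the space of quadratic forms
on $\R^3$. As $\nu(\lambda)$ is the kernel of $S^2H^2\to H^4$, its
$GL_3(\R)$-orbit is determined by the cohomology algebra. Scalars act
trivially, so each orbit is semi-algebraic of dimension at most $8$.

At $\lambda_0$, varying $l_1$ and $m_1$ changes $q_1$ to first order by an
arbitrary quadratic form in the ideal $\langle y,z\rangle$. Modulo $Q_0$
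every quadratic form is of this kind. The same applies to $q_2$ and $q_3$,
and so $\nu$ is a submersion at $\lambda_0$, and hence on a non-empty
Zariski open set $U'\subset U$. The preimage in $U'$ of a finite union of
orbits is therefore semi-algebraic of dimension at most $17$. Together with
the complement of $U'$, it lies in the zero set of a non-zero polynomial.

By Theorem~\ref{t:main} the geometrically formal $G/T_\lambda$ account for
only finitely many orbits, which gives $f$. Since $\Q^{18}$ is Zariski
dense, the same argument shows that the rational points with
$f(\lambda)\neq 0$ account for infinitely many orbits.
\end{proof}

\section{Sharpness of the finiteness theorems}\label{s:sharp}

We first show that Theorem~\ref{t:main} is false over $\Q$.

\begin{thm}\label{t:rational}
There are infinitely many geometrically formal $5$-manifolds with pairwise
non-isomorphic rational cohomology algebras.
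\end{thm}
\begin{proof}
Let $d>1$ be square-free, let $F=\Q(\sqrt d)$, and choose an integer
$a>2+\sqrt d$. The two real embeddings of $F$ make $L=\Z[\sqrt d]^2$ a
lattice in $\R^2\oplus\R^2$. This lattice is preserved by
\[
\phi=\begin{pmatrix}a+\sqrt d&-1\\1&0\end{pmatrix} \ ,
\]
whose eigenvalues on the two summands are $\kappa^{\pm1}$ and $\mu^{\pm1}$
respectively, with $\kappa>\mu>1$. Choose corresponding eigencoordinates
$x_1,\ldots,x_4$ such that $u=dx_1\wedge dx_2$ and $v=dx_3\wedge dx_4$ are
the determinant forms of the summands. Let $M_d$ be the quotient of
$\R^4/L\times\R$ by $(x,t)\mapsto(\phi x,t-1)$, with the metric
\[
dt^2+\kappa^{2t}dx_1^2+\kappa^{-2t}dx_2^2+\mu^{2t}dx_3^2+\mu^{-2t}dx_4^2 \ .
\]
The closed forms $dt$, $u$ and $v$ descend to $M_d$. They generate an
$8$-dimensional algebra preserved by $*$, which therefore consists of
harmonic forms. The $\phi$-invariant classes on the fibre $\R^4/L$ are
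spanned by $1$, $u$, $v$ and $uv$, so the Wang sequence shows that $M_d$ has
total Betti number $8$. Thus we have found all the harmonic forms, and the
metric is formal.

The Wang sequence also identifies $H^2(M_d;\Q)$ and $H^4(M_d;\Q)$ with the
invariant rational classes on the fibre. In degree two these are the
$\xi u+\bar\xi v$ with $\xi\in F$, and
$(\xi u+\bar\xi v)^2=2\xi\bar\xi\,uv$. Hence squaring on $H^2(M_d;\Q)$ is a
multiple of the norm form of $F$, whose discriminant determines $d$.
\end{proof}

The remaining examples come from families of sets. Let $Z$ be a set with
$3q$ elements, and choose an oriented orthonormal basis $e_z,e_z'$,
$z\in Z$, of the $1$-forms on $\R^{6q}$. For $S\subset Z$ let
$y_S=\prod_{z\in S}e_z\wedge e_z'$. Then $*y_S=y_{Z\setminus S}$, and
$y_Sy_T$ equals $y_{S\cup T}$ if $S$ and $T$ are disjoint, and vanishes
otherwise.

Call a family $\FF$ of $q$-element subsets of $Z$ \emph{closed} if
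$Z\setminus(S\cup T)\in\FF$ whenever $S,T\in\FF$ are disjoint. In this case
the elements $1$, $y_Z$, and $y_S$, $y_{Z\setminus S}$ for $S\in\FF$ span a
$*$-invariant subalgebra $A(\FF)\subset\Lambda_{6q}$. It is defined over
$\Q$, and is concentrated in degrees $0$, $2q$, $4q$ and $6q$.

\begin{thm}\label{t:lower}
Let $n=6q$, and suppose that $N=\lfloor\frac12(3/2)^{q/4}\rfloor\geq 2$.
Then there are at least $2^{N-1}$ pairwise non-isomorphic $*$-invariant
subalgebras of $\Lambda_n$, each of which is the real cohomology of a simply
connected formal elliptic $n$-manifold.
\end{thm}
Thus the bounds in Proposition~\ref{p:finite} and Theorem~\ref{t:elliptic}
have to be doubly exponential in $n$.

\begin{proof}
For $2\leq i\leq N$ choose independently and uniformly at random a
$q$-element set $S_i\subset Z$. Then, for $1\leq j\leq i$, choose
independently and uniformly a splitting of $Z\setminus S_i$ into $q$-element
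sets $T_{ij}$ and $U_{ij}$. This gives at most $2N^2$ sets.

Consider two of them which do not belong to a common triple
$S_i,T_{ij},U_{ij}$. If they have different indices $i$, they are
independent uniform subsets of $Z$. Otherwise, given $S_i$, they are
independent uniform subsets of $Z\setminus S_i$. The probability that they
are disjoint, and the probability that they are equal, are therefore both at
most
\[
\max\Big\{\tbinom{2q}{q}\big/\tbinom{3q}{q},\ 1\big/\tbinom{2q}{q}\Big\}
\leq(2/3)^q \ .
\]
There are at most $2N^4$ pairs, and $4N^4(2/3)^q<1$. So we can make the
choices in such a way that all the sets are distinct, and two of them are
disjoint only if they belong to a common triple.

For every $I\subset\{2,\ldots,N\}$ the sets with index $i\in I$ then form a
closed family $\FF_I$. The cubic form on the degree $2q$ part of $A(\FF_I)$
is
\[
6\sum_{i\in I}\xi_i\,Q_i \ ,\qquad Q_i=\sum_{j=1}^i\eta_{ij}\zeta_{ij} \ .
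\]
Its Hessian determinant is a non-zero multiple of
$\prod_{i\in I}\xi_i^{2i-1}Q_i$. The $Q_i$ are irreducible, being of rank at
least $4$, so the multiplicities of the linear factors determine $I$. Hence
the $A(\FF_I)$ are pairwise non-isomorphic. They are realised by simply
connected formal manifolds by Theorem~\ref{t:real}, and these are elliptic
by Theorem~\ref{t:embed}.
\end{proof}

Finally, we show that the exceptional values of $s$ in
Theorem~\ref{t:hesse} really depend on $p$.

\begin{thm}\label{t:stable}
For every positive rational $s\neq 1$ there are infinitely many $p$ for
which $A_{p,s}\otimes\R$ is isomorphic to a $*$-invariant subalgebra of
$\Lambda_{3p}$, so that $M_{p,s}$ is elliptic.
\end{thm}
\begin{proof}
There are infinitely many pairs of integers $d>r\geq 1$ with $s=2(d-r)/r$.
Fix one, and let $Z=\{\pm1\}^d\times\Z_3$, $q=2^d$ and $p=2q$. For
$v\in\Z_3^d$ put
\[
S_v=\{(\varepsilon,\varepsilon\cdot v)\ \vert\ \varepsilon\in\{\pm1\}^d\}
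\subset Z \ .
\]
These are distinct $q$-element sets. If $v$ and $w$ differ in at least two
coordinates, the signs can be chosen so that $\varepsilon\cdot(v-w)=0$, and
so $S_v$ meets $S_w$. If they differ in exactly one coordinate, and $u$ is
the third point on the line through them, then $S_u$, $S_v$ and $S_w$
partition $Z$.

For $j\in\Z_3$ let $x_j$ be the sum of the $y_{S_v}$ over all $v$ with
$v_1+\ldots+v_r=j$. The function $v_1+\ldots+v_r$ takes all three values on
a line in one of the first $r$ coordinate directions, and is constant on a
line in one of the other $d-r$ directions. Counting the lines through each
point $u$ gives
\[
x_j^2=2(d-r)\,{*x_j} \ ,\qquad x_{j+1}x_{j+2}=r\,{*x_j} \ .
\]
Thus the $x_j$ satisfy the relations~\eqref{eq:hesse}. They generate the
$8$-dimensional $*$-invariant subalgebra spanned by $1$, the $x_j$, the
$*x_j$ and $y_Z$. This is a quotient of $A_{p,s}\otimes\R$ of the same
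dimension, and hence is isomorphic to it. Ellipticity follows from
Theorem~\ref{t:embed}.
\end{proof}

\begin{rem}
We do not know whether the manifolds in Theorems~\ref{t:lower}
and~\ref{t:stable} can be chosen to be geometrically formal. Nor do we know
whether there are infinitely many rational homotopy types of simply
connected geometrically formal manifolds in some fixed dimension.
\end{rem}

\bibliographystyle{amsplain}
\begin{thebibliography}{99}

\bibitem{AZ} M.~Amann and W.~Ziller, \emph{Geometrically formal homogeneous
metrics of positive curvature}, J.~Geom. Anal. \textbf{26} (2016), 996--1010.

\bibitem{AD} M.~Artebani and I.~Dolgachev, \emph{The Hesse pencil of plane
cubic curves}, Enseign. Math. \textbf{55} (2009), 235--273.

\bibitem{AGP} T.~A.~Azzouz, M.~Ghosh and S.~Palcoux, \emph{Local Ocneanu
rigidity for separable algebra objects}, arXiv:2609.10440.

\bibitem{B} J.~Barge, \emph{Structures diff\'erentiables sur les types
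d'homotopie rationnelle simplement connexes}, Ann. Sci. \'Ecole Norm. Sup.
\textbf{9} (1976), 469--501.

\bibitem{BGM} A.~Berdnikov, L.~Guth and F.~Manin, \emph{Degrees of maps and
multiscale geometry}, Forum Math. Pi \textbf{12} (2024), e2.

\bibitem{BM} A.~Berdnikov and F.~Manin, \emph{Scalable spaces}, Invent.
Math. \textbf{229} (2022), 1055--1100.

\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real Algebraic
Geometry}, Springer 1998.

\bibitem{BH} M.~Bonk and J.~Heinonen, \emph{Quasiregular mappings and
cohomology}, Acta Math. \textbf{186} (2001), 219--238.

\bibitem{GP} M.~Ghosh and S.~Palcoux, \emph{Exchange relations and Frobenius
subalgebras}, arXiv:2511.13167.

\bibitem{GHV} W.~Greub, S.~Halperin and R.~Vanstone, \emph{Connections,
Curvature, and Cohomology}, Vol.~III, Academic Press 1976.

\bibitem{G} M.~Gromov, \emph{Metric Structures for Riemannian and
Non-Riemannian Spaces}, Birkh\"auser 1999.

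\bibitem{GN} J.-F.~Grosjean and P.-A.~Nagy, \emph{On the cohomology algebra
of some classes of geometrically formal manifolds}, Proc. London Math. Soc.
\textbf{98} (2009), 607--630.

\bibitem{HP} S.~Heikkil\"a and P.~Pankka, \emph{De Rham algebras of closed
quasiregularly elliptic manifolds are Euclidean}, Ann. of Math.
\textbf{201} (2025), 459--488.

\bibitem{He} M.~Herrmann, \emph{Homogeneous spaces, curvature and
cohomology}, arXiv:1411.1960.

\bibitem{Kan} I.~Kangasniemi, \emph{Conformally formal manifolds and the
uniformly quasiregular non-ellipticity of
$(S^2\times S^2)\#(S^2\times S^2)$}, arXiv:2008.10669.

\bibitem{Ka} T.~Kato, \emph{On the adiabatic theorem of quantum mechanics},
J.~Phys. Soc. Japan \textbf{5} (1950), 435--439.

\bibitem{K} D.~Kotschick, \emph{On products of harmonic forms}, Duke Math.
J. \textbf{107} (2001), 521--531.

\bibitem{KT} D.~Kotschick and S.~Terzi\'c, \emph{On formality of generalised
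symmetric spaces}, Math. Proc. Cambridge Philos. Soc. \textbf{134} (2003),
491--505.

\bibitem{KT2} D.~Kotschick and S.~Terzi\'c, \emph{Geometric formality of
homogeneous spaces and of biquotients}, Pacific J.~Math. \textbf{249}
(2011), 157--176.

\bibitem{MP} F.~Manin and E.~Prywes, \emph{On elliptic and quasiregularly
elliptic manifolds}, arXiv:2410.19121.

\bibitem{MSZ} A.~Milivojevi\'c, J.~Stelzig and L.~Zoller, \emph{Formality is
preserved under domination}, arXiv:2306.12364.

\bibitem{M} J.~Milnor, \emph{On the Betti numbers of real varieties}, Proc.
Amer. Math. Soc. \textbf{15} (1964), 275--280.

\bibitem{P} E.~Prywes, \emph{A bound on the cohomology of quasiregularly
elliptic manifolds}, Ann. of Math. \textbf{189} (2019), 863--883.

\bibitem{R} R.~W.~Richardson, \emph{A rigidity theorem for subalgebras of
Lie and associative algebras}, Illinois J.~Math. \textbf{11} (1967), 92--110.

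\bibitem{ST} T.~Sferruzza and A.~Tomassini, \emph{Geometrically formal
Hermitian manifolds}, arXiv:2507.10263.

\bibitem{S} D.~Sullivan, \emph{Infinitesimal computations in topology},
Publ. Math. IHES \textbf{47} (1977), 269--331.

\bibitem{T} S.~Terzi\'c, \emph{On geometric formality of rationally elliptic
manifolds in dimensions $6$ and $7$}, Publ. Inst. Math. (Beograd)
\textbf{103(117)} (2018), 211--222.

\bibitem{To} B.~Totaro, \emph{Curvature, diameter, and quotient manifolds},
Math. Res. Lett. \textbf{10} (2003), 191--203.

\end{thebibliography}

\end{document}
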